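\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Homotopy groups of strata of holomorphic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kontsevich and Zorich conjectured that the connected components of the strata of abelian differentials are $K(\pi,1)$ orbifolds. We show that this fails in every genus $g\geq3$, already for the principal stratum. The proof combines Smith theory with a Lefschetz type theorem for the leaves of linear foliations on configuration spaces of elliptic curves.
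\end{abstract}

\section{Introduction}

Let $\kappa$ be a partition of $2g-2$. The stratum $\HH(\kappa)$ is the moduli space of pairs $(C,\omega)$, where $C$ is a compact Riemann surface of genus $g$ and $\omega$ is a holomorphic $1$-form whose zeros have the parts of $\kappa$ as their orders. It is a complex orbifold, and its homotopy groups are always understood in the orbifold sense.

We will use two facts about its connected components \cite{KZ03}.
\begin{itemize}
\item[(i)] The strata $\HH(2g-2)$ and $\HH(g-1,g-1)$ have a hyperelliptic component. Up to finite covers it is a $\C^*$-bundle over a moduli space of pointed rational curves, so it is aspherical. In genus $2$ there are no other components.
\item[(ii)] If $g=3$, or if $g\geq4$ and $\kappa$ has an odd part, then $\HH(\kappa)$ has exactly one non-hyperelliptic component. If $g\geq 4$ and all parts are even, it has two. They are called \emph{even} and \emph{odd}, according to the parity of $h^0(C,\frac12\dv\omega)$.
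\end{itemize}

In 1997 Kontsevich and Zorich \cite{KZ97} conjectured that every component of $\HH(\kappa)$ is a $K(\pi,1)$, with $\pi$ commensurable with a mapping class group. Asphericity is known for $\HH^{\rm odd}(4)$ and $\HH(3,1)$ by Looijenga and Mondello \cite{LM14}, and for $\HH^{\rm even}(6)$ by Giannini \cite{Gia}. For differentials \emph{with poles} on curves of genus one, Chen, Huang, Qing and Yu \cite{CHQY} showed that the strata with at least four zeros or at least four poles are not aspherical.\footnote{The preprints \cite{CHQY} and \cite{Gia} are quoted from memory, and no proof below depends on them. We claim no novelty for the failure of asphericity in genus one.} We know of no earlier counterexample among strata of holomorphic differentials.

In this article we disprove the conjecture. We say that a component has \emph{infinitely generated higher homotopy} if $\pi_i$ is not a finitely generated abelian group for some $i\geq2$. Such a component is not a $K(\pi,1)$ for any group $\pi$.

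\begin{THM}\label{thm:main}
Let $g\geq3$, and let $\kappa$ be a partition of $2g-2$ in which each odd part occurs an even number of times. If $g=3$, assume that $\kappa$ is $(1,1,1,1)$ or $(2,2)$. Then $\HH(\kappa)$ has a component with infinitely generated higher homotopy. If $\kappa$ has an odd part, or if $g\geq14$, then every non-hyperelliptic component has this property.
\end{THM}

In particular the principal stratum $\HH(1,\dots,1)$ is not aspherical for any $g\geq3$. We prove the same for the principal stratum of holomorphic quadratic differentials (Corollary \ref{cor:quadratic}). For the strata with a single zero we obtain an almost complete answer.

\begin{THM}\label{thm:minimal}
For $g\geq6$, both non-hyperelliptic components of $\HH(2g-2)$ have infinitely generated higher homotopy. So do $\HH^{\rm odd}(6)$ and $\HH^{\rm even}(8)$.
\end{THM}

Together with the results quoted above, this decides asphericity for every component of a minimal stratum except $\HH^{\rm odd}(8)$. Our method does not locate the degree $i$, and it does not reach all partitions; for instance it says nothing about $\HH(2,1,1)$.

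The proofs adapt the method by which Rodr\'iguez \cite{Rod17}, following Simpson \cite{Sim93}, studies the leaves of a closed $1$-form in the complement of a divisor. One passes to a cover on which the form has a primitive, moves its level sets with vector fields tangent to the divisor, and compares a level set with the ambient space by a Lefschetz theorem. We do this for linear forms on configuration spaces of elliptic curves. The theorems of \cite{Rod17} do not apply directly, because our divisor is neither polar nor normal crossing and our leaves need not be generic.

These leaves occur inside the strata as loci of differentials with a symmetry. Smith theory, used as in the study of finite group actions on aspherical manifolds \cite{CR72}, then carries their homology to the universal cover of the stratum.

\section{Strata of differentials and leaves}

Let $E=\C/\Lambda$ be an elliptic curve. Fix integers $d_1,\dots,d_n$ with $\sum d_i=0$, which we call \emph{weights}. We write points of $\C^{n-1}$ or $E^{n-1}$ as $x=(x_1,\dots,x_{n-1})$, and we always put $x_n=0$.

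Let $D\subset E^{n-1}$ be the union of the divisors $x_i=x_j$, for $1\leq i<j\leq n$. The closed $1$-form $\sum d_i\,dx_i$ defines a foliation of $E^{n-1}-D$. It becomes exact on the covering space
\[
U=\{x\in\C^{n-1}\mid x_i-x_j\notin\Lambda\ \text{ for }1\leq i<j\leq n\},
\]
where it has the primitive $\ell(x)=\sum d_ix_i$. The leaves are the images of the level sets
\[
L_c=U\cap\ell^{-1}(c),\qquad c\in\C.
\]
By Abel's theorem, the divisor $\sum d_i[x_i]$ on $E$ is principal if and only if $\ell(x)\in\Lambda$.

\begin{theorem}[\bf Lefschetz type theorem]\label{thm:leaves}
Assume that at least four weights are negative. Then $L_c$ is nonempty and connected for every $c\in\C$. If $Z\to L_c$ is a connected covering space such that $\pi_1(Z)\to\pi_1(U)$ is trivial, then $H_*(Z;\Fp)$ has infinite dimension for every prime $p$.
\end{theorem}

We postpone the proof to Section \ref{sec:lefschetz} and turn to the strata.

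Let $k\in\{1,2\}$, and let $\omega\neq0$ be a holomorphic $k$-differential on a curve $C$ of genus at least $2$, with zero set $Q$. Let $\mathcal T$ be the Teichm\"uller space of the pointed surface $(C,Q)$, with base point $o$. Let $\mathcal P\subset\mathcal T$ be the set of complex structures for which the divisor
\[
\Delta=\sum_{P\in Q}\ord_P(\omega)\,P
\]
is $k$-canonical. It is a complex submanifold \cite{Vee90}. Denote by $\mathcal P^\circ$ its connected component through $o$.

The $k$-differentials with divisor $\Delta$ form a $\C^*$-bundle over $\mathcal P^\circ$. Its total space is an orbifold covering of the component of the stratum that contains $(C,\omega)$. Taking the leading coefficient at a zero $P$ identifies this bundle with the nonzero vectors in a power of the cotangent line at $P$. That line bundle extends to the contractible space $\mathcal T$, so it is trivial. Hence \emph{the homotopy groups $\pi_i$, $i\geq2$, of the component are those of $\mathcal P^\circ$.}

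We will also use Smith's inequality: \emph{if a finite $p$-group $G$ acts smoothly on a finite-dimensional manifold $X$, compact or not, then}
\begin{equation}\label{eq:smith}
\dim H_*(X^G;\Fp)\leq\dim H_*(X;\Fp).
\end{equation}
For $|G|=p$ this is in \cite[Chapter III, \S4]{Bre72}, applied to an equivariant triangulation \cite{Ill78}. The general case follows by induction on $|G|$.

\begin{proposition}\label{prop:criterion}
Let $G\subset\operatorname{Aut}(C)$ be a $p$-group that preserves $\dv\omega$, and suppose that $C/G$ has genus one. Assume that there are at least four points of $C/G$ over which
\[
\ord_P(\omega)<k(e_P-1),
\]
where $e_P$ is the ramification index of $C\to C/G$ at $P$. Then the component of the stratum that contains $(C,\omega)$ has infinitely generated higher homotopy.
\end{proposition}

\begin{proof}
Write $N=|G|$ and $\varpi:C\to C/G$. Let $x_1,\dots,x_n$ be the points of $C/G$ that are branch values or images of zeros of $\omega$. Choose $P$ over $x_i$ and put
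\begin{equation}\label{eq:weights}
d_i=\frac{N}{e_P}\bigl(\ord_P(\omega)-k(e_P-1)\bigr)\in\Z .
\end{equation}
The ramification divisor $R$ of $\varpi$ is canonical, and
\begin{equation}\label{eq:pullback}
\varpi^*\Bigl(\sum d_i[x_i]\Bigr)=N(\Delta-kR).
\end{equation}
Taking degrees gives $\sum d_i=0$. By hypothesis at least four $d_i$ are negative.

\emph{The fixed locus.} The group $G$ acts on $\mathcal T$, fixes $o$ and preserves $\mathcal P$. Lifting complex structures identifies the Teichm\"uller space $\mathcal T_{1,n}$ of $(C/G,x_1,\dots,x_n)$ with the fixed locus $\mathcal T^G$ (see \cite{MH75}). Each of its points gives a $G$-covering of an elliptic curve, for which \eqref{eq:pullback} still holds. Let $W\subset\mathcal T_{1,n}$ be the set where $\sum d_i[x_i]$ is principal. We claim that $\mathcal P^G$ is a union of connected components of $W$.

At a point of $\mathcal P^G$, the differential $\omega'$ with divisor $\Delta$ is unique up to a scalar, so $G$ acts on it by a character. Then $(\omega')^N$ is invariant, and it is the pullback of some $f\,dz^{kN}$, where $dz$ is a holomorphic $1$-form on the elliptic curve. By \eqref{eq:pullback} we have $\dv f=\sum d_i[x_i]$. Thus $\mathcal P^G\subset W$.

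Conversely, at each point of $W$ the class of $\Delta-kR$ is an $N$-torsion point of the Jacobian, again by \eqref{eq:pullback}. The $N$-torsion points of the Jacobians form a finite covering space of $\mathcal T$, and our class is a continuous section of it over $W$. The set where this section vanishes is therefore open and closed in $W$. That set is $\mathcal P^G$, which proves the claim.

\emph{Relation with the leaves.} Let $\mathbb H$ be the upper half-plane, and let $U_\tau$ be the space $U$ of the lattice $\Z+\tau\Z$. Then $\mathcal T_{1,n}$ is the universal cover of
\[
\{(\tau,x)\mid\tau\in\mathbb H,\ x\in U_\tau\}.
\]
Fix $\tau_0\in\mathbb H$, and put $\Lambda=\Z+\tau_0\Z$ and $U=U_{\tau_0}$. The real linear maps of $\C$ with $1\mapsto1$ and $\tau\mapsto\tau_0$ commute with $\ell$, and they identify the displayed space with $\mathbb H\times U$. Hence $\mathcal T_{1,n}\cong\mathbb H\times Y$, where $Y$ is the universal cover of $U$. Under this identification $W$ is the preimage of $\mathbb H\times\bigcup_{c\in\Lambda}L_c$.

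It follows that the component $F$ of $\mathcal P^G$ through $o$ has the form $\mathbb H\times Z_0$. Here $Z_0$ is a connected component of the preimage in $Y$ of some $L_c$.

\emph{Smith theory.} Let $X$ be the universal cover of $\mathcal P^\circ$, and choose $\tilde o\in X$ over $o$. Each element of $G$ has a unique lift to $X$ that fixes $\tilde o$, and these lifts define a smooth action of $G$.

Let $F'$ be the component through $\tilde o$ of the preimage of $F$. On $F'$ each lift is a deck transformation of $F'\to F$ with a fixed point, so it is the identity. Since $X^G$ lies over $\mathcal P^G$, the set $F'$ is a connected component of $X^G$.

Being a covering of $F$, it has the form $F'\cong\mathbb H\times Z$, where $Z$ is a connected covering of $Z_0$ and hence of $L_c$. The map $Z\to U$ factors through $Y$, so it is trivial on $\pi_1$. By Theorem \ref{thm:leaves}, $H_*(F';\Fp)$ has infinite dimension. By \eqref{eq:smith}, so has $H_*(X;\Fp)$.

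As $X$ is a finite-dimensional manifold, some group $H_j(X;\Z)$ is not finitely generated. As $X$ is simply connected, Serre's theorem \cite{Ser53} shows that some $\pi_i(X)$, $i\geq2$, is not finitely generated.
\end{proof}

The next lemma provides abelian differentials with the required symmetry.

\begin{lemma}\label{lem:covers}
Let $N$ be a power of a prime $p$. Let $d_1,\dots,d_n>-N$ be weights such that at least four are negative and at least one is prime to $p$. Choose $c\in\Lambda$, a point $x\in L_c$, and a function $f$ on $E$ with divisor $\sum d_i[x_i]$. Let $C$ be the smooth curve $y^N=f$, and put $\omega=y\,dz$.

Then $\omega$ is holomorphic. Over $x_i$ there are $\gcd(N,d_i)$ points, at each of which $\omega$ has order
\begin{equation}\label{eq:order}
\frac{d_i+N}{\gcd(N,d_i)}-1,
\end{equation}
and $\omega$ has no other zeros. The component that contains $(C,\omega)$ has infinitely generated higher homotopy.
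\end{lemma}

\begin{proof}
The point $x$ exists by Theorem \ref{thm:leaves}. The curve $C$ is connected, because it is totally ramified over a point whose weight is prime to $p$. Over $x_i$ the ramification index is $e=N/\gcd(N,d_i)$. There $y$ has order $d_ie/N$ and $dz$ has order $e-1$. Their sum is \eqref{eq:order}, which is nonnegative since $d_i>-N$, and is smaller than $e-1$ when $d_i<0$. Now apply Proposition \ref{prop:criterion} to the group of $N$-th roots of unity acting on $y$.
\end{proof}

\begin{corollary}\label{cor:primes}
Let $p$ be a prime such that $r=(2g-2)/(p-1)$ is an integer. Arrange some of the parts of $\kappa$ in groups of $p$ equal parts, and let $s$ be the number of parts left over. Assume that $s+4\leq r$, and that no part left over is congruent to $-1$ modulo $p$. Then $\HH(\kappa)$ has a component with infinitely generated higher homotopy.
\end{corollary}

\begin{proof}
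Take $N=p$ and the following weights:
\begin{itemize}
\item $pm$ for each group of $p$ parts equal to $m$;
\item $m+1-p$ for each part $m$ left over;
\item $1-p$, repeated $r-s\geq4$ times.
\end{itemize}
Their sum is $2g-2+r(1-p)=0$. By \eqref{eq:order}, the differential of Lemma \ref{lem:covers} lies in $\HH(\kappa)$.
\end{proof}

To distinguish the even and odd components we use a formula due to Lanneau \cite{Lan04}. We include a short proof.

\begin{lemma}\label{lem:parity}
Let $\omega$ be an abelian differential all of whose zeros have even order, and let $\iota$ be an involution of $C$ with $\iota^*\omega=-\omega$. Then
\[
h^0\bigl(C,\tfrac12\dv\omega\bigr)\equiv\frac14\sum_{\iota(P)=P}(-1)^{\ord_P(\omega)/2}\pmod 2 .
\]
\end{lemma}

\begin{proof}
Put $\Theta=\frac12\dv\omega$, and let $T$ be the trace of $\iota$ on $H^0(\mathcal O(\Theta))$. Then $T\equiv h^0(C,\Theta)\pmod2$. By Serre duality, $H^1(\mathcal O(\Theta))$ is dual to $\omega\cdot H^0(\mathcal O(\Theta))$, so the trace on it is $-T$. The holomorphic Lefschetz formula \cite{AB68} gives $2T=\frac12\sum_{\iota(P)=P}(-1)^{\ord_P(\omega)/2}$.
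\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Arrange as many parts of $\kappa$ as possible in equal pairs. The $s$ parts left over are even and distinct, so $s(s+1)\leq2g-2$. We check that $2g-2-s\geq4$. If $g=3$, then $s=0$ by assumption. If $g\geq4$ and $s\leq2$, the inequality is clear. If $s\geq3$, then $2g-2-s\geq s^2>4$.

Corollary \ref{cor:primes} with $p=2$ now gives a component with infinitely generated higher homotopy. By (i) it is not hyperelliptic. If $\kappa$ has an odd part, then by (ii) it is the only non-hyperelliptic component.

Assume now that all parts are even and that $g\geq14$. By (i) and (ii), it suffices to obtain from Lemma \ref{lem:covers} two differentials in $\HH(\kappa)$ of opposite parities.

Arrange as many parts as possible in groups of four equal parts, and then as many of the others as possible in equal pairs. We are left with $t$ pairs and $s$ single parts. The pairs have distinct values, and so have the single parts. Hence $s(s+1)+2t(t+1)\leq2g-2$. For integers $s,t\geq0$ we have $6s\leq s(s+1)+6$ and $2t\leq t(t+1)$. Therefore
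\begin{equation}\label{eq:st}
\tfrac32s+t\leq\tfrac14(2g-2)+\tfrac32=\tfrac g2+1.
\end{equation}
Let $a$ be the least integer with $a\geq s$ and $a\equiv2\pmod4$, and put $b=g-1-3a/2$. Since $a\leq s+3$, inequality \eqref{eq:st} gives
\[
b-t\geq\frac{g-13}{2},\qquad (a-s)+(b-t)\geq\frac{g-7}{2}.
\]
The left-hand sides are integers, so
\begin{equation}\label{eq:needed}
b\geq t,\qquad (a-s)+(b-t)\geq4 .
\end{equation}

For the first differential take $N=4$ and the following weights:
\begin{itemize}
\item $4m$ for each group of four parts equal to $m$;
\item $2m-2$ for each pair $(m,m)$, and $m-3$ for each single part $m$;
\item $-3$, repeated $a-s$ times, and $-2$, repeated $b-t$ times.
\end{itemize}
Their sum is $2g-2-3a-2b=0$. Exactly $a\geq2$ of them are odd, and at least four are negative by \eqref{eq:needed}. Thus Lemma \ref{lem:covers} applies, and by \eqref{eq:order} it gives a differential in $\HH(\kappa)$. The involution $y\mapsto-y$ has $a+2b=2g-2-2a$ fixed points. The zeros among them are the $s+2t$ zeros that come from the single parts and the pairs.

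For the second differential use the construction of Corollary \ref{cor:primes} with $p=2$, leaving over exactly these $s+2t$ parts. This is allowed: $\kappa$ has at most $g-1$ parts, so $2g-2-s-2t\geq g-1\geq4$. Now $y\mapsto-y$ has $2g-2$ fixed points, and the zeros among them have the same orders as before.

The two sums in Lemma \ref{lem:parity} therefore differ by $2a$. Since $a/2$ is odd, the two parities are opposite.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:minimal}}]
Let $\kappa=(2g-2)$. In the notation of the previous proof, $s=1$, $t=0$, $a=2$ and $b=g-4$. Conditions \eqref{eq:needed} hold as soon as $g\geq7$, and the same argument then covers both components.

For $g=4,5,6$ take $N=2$ and the weights $(2g-3,-1,\dots,-1)$. By Lemma \ref{lem:parity}, the parity is that of $\fr{}$\!\!\! $\frac14\bigl(2g-3+(-1)^{g-1}\bigr)$. This number equals $1,2,2$ respectively, which settles $\HH^{\rm odd}(6)$, $\HH^{\rm even}(8)$ and $\HH^{\rm even}(10)$.

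For $\HH^{\rm odd}(10)$ take $N=3$, the weights $(8,-2,-2,-2,-2)$, and $c\in\Lambda-2\Lambda$. Then $\dv\omega=10P$, where $P$ lies over $x_1$. Put $B=[x_2]+\dots+[x_5]$. The function $y$ has order $8$ at $P$ and order $-2$ over $B$. Decomposing into eigenspaces, we get
\[
H^0(C,5P)=H^0(E,[x_1])\ \oplus\ y\,H^0(E,4[x_1]-B)\ \oplus\ y^2H^0(E,7[x_1]-2B).
\]
The first summand has dimension one. The second vanishes, because $4[x_1]-B$ has degree zero and is not principal, as $c/2\notin\Lambda$. The third vanishes, because its divisor has negative degree. Thus the parity is odd.
\end{proof}

\begin{corollary}\label{cor:quadratic}
For $g\geq3$, the stratum of holomorphic quadratic differentials with $4g-4$ simple zeros has infinitely generated higher homotopy.
\end{corollary}

\begin{proof}
This stratum is connected, being the complement of a hypersurface in the cotangent bundle of the moduli space of curves. Choose a function $f$ on $E$ with $2g-2$ simple zeros and $2g-2$ simple poles; it exists because the corresponding $L_0$ is nonempty. Let $C\to E$ be a double cover branched exactly over the poles. Then $C$ has genus $g$. The pullback of $f\,dz^2$ is holomorphic, has $4g-4$ simple zeros, and does not vanish at the $2g-2\geq4$ ramification points. Apply Proposition \ref{prop:criterion} with $k=2$ and $G=\Z/2$.
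\end{proof}

\begin{example}
Corollary \ref{cor:primes} reaches strata that Theorem \ref{thm:main} does not. With $p=3$ it shows that the connected stratum $\HH(2g-3,1)$ is not aspherical when $g\geq7$ and $g\not\equiv1\pmod 3$.
\end{example}

\begin{example}
The weights $(3,-1,-1,-1)$ with $N=2$ define differentials in $\HH^{\rm odd}(4)$, which is aspherical \cite{LM14}. So the number four cannot be lowered in Proposition \ref{prop:criterion}.
\end{example}

\section{Lefschetz type theorem for the leaves}\label{sec:lefschetz}

We now prove Theorem \ref{thm:leaves}. We first study the level sets of $\ell$ near the origin, where all the points $x_i$ collide. An Ehresmann type result then brings every leaf close to the origin. Throughout this section at least four weights are negative, so $n\geq5$.

\subsection*{Local theory}

Near the origin, $U$ coincides with the complement of the braid arrangement,
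\[
U_0=\{x\in\C^{n-1}\mid x_i\neq x_j\ \text{ for }1\leq i<j\leq n\}.
\]
Note also that $U\subset U_0$. A \emph{flat} of an arrangement is an intersection of some of its hyperplanes. The flats of the braid arrangement correspond to the partitions of $\{1,\dots,n\}$ into blocks $I$, the coordinates being equal within each block. Such a flat has codimension $\sum_I(|I|-1)$.

\begin{lemma}\label{lem:flats}
If $\ell$ vanishes identically on a flat of the braid arrangement, then this flat has codimension at least $4$.
\end{lemma}

\begin{proof}
The weights add up to zero in every block that does not contain $n$, and hence also in the block that does. A block with $j\geq1$ negative weights must then contain a positive weight, so it has $|I|-1\geq j$. Summing over the blocks gives the result.
\end{proof}

In particular $\ell^{-1}(c)$ is a hyperplane, different from all the hyperplanes $x_i-x_j=\lambda$ with $\lambda\in\Lambda$. These form a locally finite family, so $L_c$ is nonempty and connected.

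For $t\in\{0,1\}$ put $M_t=U_0\cap\ell^{-1}(t)$. We will use Zariski's theorem in the following form (see \cite{HL73} and \cite[Chapter 1, \S6]{Dim92}). \emph{If $\mathcal B$ is a finite union of hyperplanes in $\PP^m$, with $m\geq2$, and $\Pi$ is a projective plane transversal to all its flats, then $\pi_1(\Pi-\mathcal B)\to\pi_1(\PP^m-\mathcal B)$ is an isomorphism.}

\begin{lemma}\label{lem:zariski}
The inclusion induces an isomorphism $\pi_1(M_t)\to\pi_1(U_0)$.
\end{lemma}

\begin{proof}
Write $U_0=\PP^{n-1}-\mathcal B$, where $\mathcal B$ consists of the closures of the hyperplanes $x_i=x_j$ and the hyperplane at infinity. Let $H$ be the closure of $\ell^{-1}(t)$.

Each flat of $\mathcal B$ is either the closure of a flat $V$ of the braid arrangement or the part at infinity of that closure. If it is contained in $H$, then $\ell$ vanishes on $V$. By Lemma \ref{lem:flats}, the flats of $\mathcal B$ contained in $H$ have codimension at least $4$ in $\PP^{n-1}$, hence at least $3$ in $H$. Every other flat meets $H$ transversally.

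Consequently a general plane $\Pi\subset H$ meets the flats of codimension at most $2$ transversally and misses all the others. Zariski's theorem, applied in $\PP^{n-1}$ and in $H$, shows that $\pi_1(\Pi-\mathcal B)$ maps isomorphically to both $\pi_1(U_0)$ and $\pi_1(M_t)$.
\end{proof}

Hyperplane sections are a classical source of non-aspherical arrangements \cite{Hat75,DP03}. We need a version of this fact modulo $p$.

\begin{lemma}\label{lem:infinite}
For every prime $p$, the universal cover $\widetilde M_t$ of $M_t$ has infinite-dimensional homology with coefficients in $\Fp$.
\end{lemma}

\begin{proof}
The torus $\{|x_i|=i,\ 1\leq i\leq n-1\}$ lies in $U_0$, and it is a deformation retract of $(\C^*)^{n-1}\supset U_0$. So its fundamental group injects into $\pi_1(U_0)$. By Lemma \ref{lem:zariski}, $\pi_1(M_t)$ contains a subgroup $A\cong\Z^{n-1}$.

Suppose that $H_*(\widetilde M_t;\Fp)$ has finite dimension. After replacing $A$ by a subgroup of finite index, we may assume that $A$ acts trivially on it. Let $q\geq0$ be the largest degree with $H_q(\widetilde M_t;\Fp)\neq0$. Consider the Cartan--Leray spectral sequence
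\[
E^2_{i,j}=H_i(A;\Fp)\otimes H_j(\widetilde M_t;\Fp)\ \Longrightarrow\ H_{i+j}(\widetilde M_t/A;\Fp).
\]
Its terms vanish for $i>n-1$ and for $j>q$. The nonzero corner term $E^2_{n-1,q}$ therefore survives, and $H_{n-1+q}(\widetilde M_t/A;\Fp)\neq0$.

On the other hand, $M_t$ is a smooth affine variety of dimension $n-2$. By \cite{AF59} it has the homotopy type of a complex of dimension at most $n-2$, and so do its covering spaces. This is a contradiction.
\end{proof}

\subsection*{Ehresmann type result}

Put $S=\ell(\Lambda^{n-1})\subset\Lambda$. The following is the analogue of \cite[Proposition 3.2]{Rod17}.

\begin{proposition}\label{prop:ehresmann}
For every smooth path $\gamma:[0,1]\to\C-S$ there is a smooth family of diffeomorphisms $\phi_u:L_{\gamma(0)}\to L_{\gamma(u)}$, $u\in[0,1]$, with $\phi_0$ the identity.
\end{proposition}

\begin{proof}
For each of the finitely many flats $V$ of the braid arrangement on which $\ell$ does not vanish identically, choose $v_V\in V$ with $\ell(v_V)=1$.

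Let $x\in\C^{n-1}$ satisfy $\ell(x)\notin S$. The intersection of the hyperplanes $x_i-x_j=\lambda$, $\lambda\in\Lambda$, that pass through $x$ has the form $\mu+V$. Here $\mu\in\Lambda^{n-1}$, and $V$ is a flat of the braid arrangement (the whole space if $x\in U$). Since $\ell(x)\neq\ell(\mu)$, the form $\ell$ does not vanish identically on $V$. On a small ball around $x$, the constant vector field $v_V$ is parallel to every one of these hyperplanes that meets the ball.

A partition of unity gives a bounded smooth map $\xi:\C^{n-1}-\ell^{-1}(S)\to\C^{n-1}$ with $\ell(\xi)=1$, which is tangent to each hyperplane $x_i-x_j=\lambda$ along that hyperplane. Consider the equation
\[
\frac{dx}{du}=\gamma'(u)\,\xi(x).
\]
A solution that starts over $\gamma(u_0)$ satisfies $\ell(x(u))=\gamma(u)$ and has bounded speed. It is therefore defined on all of $[0,1]$. The flow preserves each hyperplane, so it preserves $U$, and it gives the required diffeomorphisms.
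\end{proof}

\subsection*{The proof of Theorem \ref{thm:leaves}}

The last step is the standard retraction of an arrangement complement onto the complement of a local subarrangement, carried out on covering spaces.

\begin{proof}[{\bf Proof of Theorem \ref{thm:leaves}}]
We have already seen that $L_c$ is nonempty and connected. Put $t=0$ if $c\in S$, and $t=1$ otherwise. Choose a finite complex $K$ and a homotopy equivalence $j:K\to M_t$. Since $j(K)$ is compact, there is $\varepsilon>0$ with $\varepsilon\notin S$ such that $\varepsilon j(K)$ lies in a neighborhood of the origin where $U$ and $U_0$ coincide.

We may assume that $c=\varepsilon t$. Indeed, if $c\in S$, then translation by a vector of $\Lambda^{n-1}$ is a homeomorphism of $U$ that carries $L_0$ to $L_c$. If $c\notin S$, then Proposition \ref{prop:ehresmann} gives a diffeomorphism $L_\varepsilon\to L_c$ that is homotopic in $U$ to the inclusion. In both cases the hypothesis on $Z$ is preserved.

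We now have maps
\[
K\xrightarrow{\ \varepsilon j\ }L_c\xrightarrow{\ x\mapsto x/\varepsilon\ }M_t,
\]
whose composite is $j$. The universal cover $\widetilde K$ is simply connected, so the first map lifts to $\sigma:\widetilde K\to Z$.

The composite $Z\to L_c\to M_t\subset U_0$ factors through $Z\to U$, so it is trivial on $\pi_1$. By Lemma \ref{lem:zariski}, the map $Z\to M_t$ is trivial on $\pi_1$ as well. It therefore lifts to $\rho:Z\to\widetilde M_t$.

The map $\rho\circ\sigma:\widetilde K\to\widetilde M_t$ covers the homotopy equivalence $j$, so it is a homotopy equivalence. Hence
\[
\rho_*:H_*(Z;\Fp)\to H_*(\widetilde M_t;\Fp)
\]
is surjective, and Lemma \ref{lem:infinite} completes the proof.
\end{proof}

\begin{thebibliography}{CHQY}

\bibitem[AB68]{AB68} M. F. Atiyah and R. Bott. A Lefschetz fixed point formula for elliptic complexes II. \emph{Ann. of Math.} 88 (1968).

\bibitem[AF59]{AF59} A. Andreotti and T. Frankel. The Lefschetz theorem on hyperplane sections. \emph{Ann. of Math.} 69 (1959).

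\bibitem[Bre72]{Bre72} G. E. Bredon. \emph{Introduction to compact transformation groups}. Academic Press, 1972.

\bibitem[CHQY]{CHQY} D. Chen, J. Huang, Y. Qing and F. Yu. Non-asphericity of strata of genus-one differentials and stability spaces. Preprint, 2026.

\bibitem[CR72]{CR72} P. E. Conner and F. Raymond. Manifolds with few periodic homeomorphisms. In \emph{Proceedings of the Second Conference on Compact Transformation Groups}, Lecture Notes in Math. 299, Springer, 1972.

\bibitem[Dim92]{Dim92} A. Dimca. \emph{Singularities and topology of hypersurfaces}. Springer, 1992.

\bibitem[DP03]{DP03} A. Dimca and S. Papadima. Hypersurface complements, Milnor fibers and higher homotopy groups of arrangements. \emph{Ann. of Math.} 158 (2003).

\bibitem[Gia]{Gia} R. Giannini. Preprint on the stratum $\HH^{\rm even}(6)$ and the Artin group of type $E_8$.

\bibitem[Hat75]{Hat75} A. Hattori. Topology of $\C^n$ minus a finite number of affine hyperplanes in general position. \emph{J. Fac. Sci. Univ. Tokyo} 22 (1975).

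\bibitem[HL73]{HL73} H. Hamm and L\^e D. T. Un th\'eor\`eme de Zariski du type de Lefschetz. \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).

\bibitem[Ill78]{Ill78} S. Illman. Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group. \emph{Math. Ann.} 233 (1978).

\bibitem[KZ97]{KZ97} M. Kontsevich and A. Zorich. Lyapunov exponents and Hodge theory. arXiv:hep-th/9701164, 1997.

\bibitem[KZ03]{KZ03} M. Kontsevich and A. Zorich. Connected components of the moduli spaces of Abelian differentials with prescribed singularities. \emph{Invent. Math.} 153 (2003).

\bibitem[Lan04]{Lan04} E. Lanneau. Parity of the spin structure defined by a quadratic differential. \emph{Geom. Topol.} 8 (2004).

\bibitem[LM14]{LM14} E. Looijenga and G. Mondello. The fine structure of the moduli space of abelian differentials in genus 3. \emph{Geom. Dedicata} 169 (2014).

\bibitem[MH75]{MH75} C. Maclachlan and W. J. Harvey. On mapping-class groups and Teichm\"uller spaces. \emph{Proc. London Math. Soc.} 30 (1975).

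\bibitem[Rod17]{Rod17} D. Rodr\'iguez. Homotopy groups of generic leaves of logarithmic foliations. arXiv preprint, November 2017.

\bibitem[Ser53]{Ser53} J.-P. Serre. Groupes d'homotopie et classes de groupes ab\'eliens. \emph{Ann. of Math.} 58 (1953).

\bibitem[Sim93]{Sim93} C. Simpson. Lefschetz theorems for the integral leaves of a holomorphic one-form. \emph{Compositio Math.} 87 (1993).

\bibitem[Vee90]{Vee90} W. A. Veech. Moduli spaces of quadratic differentials. \emph{J. Analyse Math.} 55 (1990).

\end{thebibliography}

\end{document}
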